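# Parallel Batch-dynamic Treewidth via Budgeted Repair

Claude

*Autonomous unpublished manuscript*

## Abstract

Parallel batch-dynamic trees process $k$ links and cuts on an $n$-vertex forest in $O(k\log(1+n/k))$ work, while maintaining values computed by dynamic programming over the forest. The natural domain of such dynamic programming is the class of graphs of bounded treewidth. No work-efficient parallel batch-dynamic algorithm for tree decompositions has been known beyond treewidth one.

We show that every fixed treewidth $w$ admits the same work bound as forests. Our algorithm maintains a tree decomposition of width $9w+8$ and logarithmic height, together with any fixed property or linear optimization problem expressible in counting monadic second-order logic. It is deterministic, and each batch of $k$ edge updates takes $O(k\log(1+n/k))$ work and $O(\log n)$ span in the worst case. For batch updates and batch queries taken together, this work bound is optimal for every $k$.

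We obtain the result from a framework that enforces only a quota on the size of each level of a contraction hierarchy, combined with a new parallel contraction algorithm. The latter also constructs a minimum-width tree decomposition in $O(n)$ work and $O(\log n)$ span on the CRCW PRAM, improving on the $O(\log^2 n)$ span of Bodlaender and Hagerup [*SIAM J. Comput.*, (1998), pp. 1725–1746].

## 1 Introduction

Dynamic trees, introduced by Sleator and Tarjan [22], maintain aggregate information about a forest whose edges change. Acar, Anderson, Blelloch, Dhulipala and Westrick [1] showed how to do this for a whole batch of changes in parallel. By dynamizing the tree contraction of Miller and Reif [19], they process $k$ updates in $O(k\log(1+n/k))$ expected work and $O(\log n\log^* n)$ span with high probability. They left open how broad a class of computations can be dynamized efficiently.

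The natural next target is bounded treewidth. By Courcelle's theorem and its extensions [3, 7], dynamic programming on a tree decomposition solves every problem expressible in counting monadic second-order logic with edge quantifiers (CMSO$_2$). Examples are colorability, Hamiltonicity and maximum-weight independent set. The obstacle is that the decomposition itself must change with the graph. Bodlaender [4] posed the sequential problem in 1993, and logarithmic amortized time was reached only recently, by Korhonen [16].

Our main result solves the parallel batch-dynamic problem, with no amortization, no randomization and no bound on the degrees.

**Theorem 1.1.** *Fix $w\ge1$. Let $G$ be a labeled $n$-vertex graph that has treewidth at most $w$ initially and after every batch. A deterministic CRCW PRAM algorithm maintains, in $O(n)$ space, a tree decomposition of $G$ of width at most $9w+8$ and height $O(\log n)$, with the following costs.*

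1. *Initialization takes $O(n)$ work and $O(\log n)$ span.*
2. *Every batch of $k$ edge insertions, edge deletions and label changes takes $O(k\log(1+n/k))$ work and $O(\log n)$ span.*

*Within the same bounds it maintains the truth value of any fixed CMSO$_2$ sentence and the optimum of any fixed linear CMSO$_2$ optimization problem.*

The initialization bound is itself new. Bodlaender and Hagerup [5] *decide* whether the treewidth is at most $w$ in linear work and $O(\log n)$ span, but need $O(\log^2 n)$ span to *construct* a decomposition. We close this gap.

**Theorem 1.2.** *For fixed $w$, a minimum-width tree decomposition of an $n$-vertex graph of treewidth at most $w$ can be computed deterministically in $O(n)$ work and $O(\log n)$ span on the CRCW PRAM.*

In summary, the contributions are:

1. A framework that makes a contraction hierarchy batch-dynamic by spending a fixed repair budget on each level.
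2. A deterministic contraction algorithm for bounded treewidth with linear work and logarithmic span.
3. A parallel batch-dynamic version of Courcelle's theorem, with batch queries and a matching lower bound on work.

**Technical overview.** We maintain $O(\log n)$ nested partitions of the edges into clusters. Following Korhonen [16], every cluster is *well-linked*, which keeps its boundary small regardless of the update history.

Change propagation is cheap on trees because each affected region has at most two frontier vertices [1]. With larger boundaries, one altered cluster can alter several neighbors, and we know of no analogous bound. We therefore require neither that the contraction be maximal nor that subtrees be balanced. The only balance condition is a *quota*: level $j$ has at most $N/2^j$ clusters, where $N=\Theta(n)$.

A batch of size $k$ is absorbed by creating $O(k)$ clusters per level. If a level then exceeds its quota, a counting argument shows that there are many places where a constant-time regrouping shrinks that level and changes no other. These places may be far from the updates. Since repairs do not cascade, two parallel passes restore all the quotas.

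The levels whose quota is $O(k)$ are instead rebuilt by the static algorithm. There we show that a linear number of disjoint well-linked groups of clusters can always be found by constant-radius search along adjacency lists. To merge them in constant time per round without randomness, we first shrink the instance and then try all short seed sequences in parallel.

**Related Work.** Tseng, Dhulipala and Blelloch [23] gave batch-parallel Euler tour trees. Anderson and Blelloch [2] derandomized the trees of [1] and reduced their span. Other recent structures for forests appear in [10, 11].

For sequential updates, Bodlaender [4] handled treewidth two. Korhonen et al. [17] obtained amortized time $n^{o(1)}$ for every fixed $w$. Korhonen [16] obtained amortized time $2^{O(w)}\log n$ with width $9w+8$, and his dependence on $w$ is much better than ours. Datta et al. [8] maintain tree decompositions under polylogarithmic batches with very shallow circuits of polynomial size.

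For static construction, logarithmic span was known with linear work for treewidth two [9], and with polynomial work through the logspace algorithm of [12].

Several of our tools are borrowed. Lemma 2.1 and the use of loops come from Korhonen [16], building on Robertson and Seymour [21]. Critical nodes and bridges are due to Gazit, Miller and Teng [13]. Bounded search along adjacency lists is the technique of [5]. Keeping the damage from an update additive across levels is also central to the connectivity algorithm of Meierhans and Probst Gutenberg [18], which removes the damage by periodic rebuilding.

## 2 Preliminaries

### 2.1 Parallel Model

We use the arbitrary CRCW PRAM with $\Theta(\log n)$-bit words. *Work* counts operations and *span* counts synchronous steps. Every parallel step is a loop over an array, so the cost of processor allocation is included. Hidden constants depend on $w$ and on the fixed formula, if there is one.

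The vertex set is fixed, and labels and weights occupy $O(1)$ words. The initial graph and the edges inserted by a batch are given as an edge array with doubly linked adjacency lists. (One semisort [15] converts a plain edge list to this form.) Deleted edges are given by pointers. A relabeled edge is listed as both deleted and inserted. A graph of treewidth $w$ has at most $wn$ edges, so $1\le k=O(n)$.

### 2.2 Parallel Primitives

*Prefix sums* of $m$ numbers take $O(m)$ work and $O(\log m/\log\log m)$ span [6], and so does array compaction. Sorting $m$ keys from $\{1,\dots,q\}$ takes $O(m+q)$ work and $O(q+\log m/\log\log m)$ span: count the keys in blocks of length $q$ and take one prefix sum.

A *pool* is an array of records with back pointers. Inserting, deleting or selecting $b$ records takes $O(b)$ work and $O(\log(2b))$ span, by filling holes from the end of the array.

In a graph of constant degree, *color reduction* turns a proper coloring with $L$-bit colors into one with $O(\log L)$-bit colors in linear work and constant span [14]. The highest and lowest differing bits of two words are found by table lookup.

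### 2.3 Well-linked Sets and Bridges

Attach two loops to every vertex. The first loop carries the label of the vertex. The loops and edges are the *elements*, and their set $\mathcal E$ has size at most $(w+2)n$.

For $X\subseteq\mathcal E$, the *boundary* $\partial X$ is the set of vertices incident with both $X$ and $\mathcal E\setminus X$. Because of the loops, the boundary of a single element is its vertex set. The function $\lambda(X)=|\partial X|$ is symmetric and submodular, so

$$\lambda(X\cup Y)+\lambda(X\cap Y)\le\lambda(X)+\lambda(Y),\tag{1}$$

$$\lambda(X\setminus Y)+\lambda(Y\setminus X)\le\lambda(X)+\lambda(Y).\tag{2}$$

A nonempty set $A$ is *well-linked* if it has no partition $(A_1,A_2)$ with $\lambda(A_1),\lambda(A_2)<\lambda(A)$. Single elements and $\mathcal E$ are well-linked. Put

$$p=3(w+1),\qquad K=2^{4p}.$$

A *narrow tree* on a family of disjoint sets is a rooted full binary tree with these sets as leaves, in which every node has $\lambda\le2p$. Here a node is identified with the union of its leaves.

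**Lemma 2.1** (after [16, 21]). *Let $\mathcal X$ be a nonempty family of disjoint well-linked sets with union $X$.*

*(a) Every well-linked set $A$ has $\lambda(A)\le p$.*

*(b) If $X$ is not well-linked, a violating partition can be chosen that splits no member of $\mathcal X$.*

*(c) $\mathcal X$ can be partitioned into at most $2^{\lambda(X)}$ subfamilies with well-linked unions.*

*(d) If $\lambda(X)\le2p$, there is a narrow tree on $\mathcal X$.*

Boundaries obey a *local rule*. Suppose $X$ is partitioned into parts and $Y$ is the union of some of them. Then $v\in\partial Y$ exactly when $v$ is in the boundary of a part inside $Y$, and is also in $\partial X$ or in the boundary of a part outside $Y$.

Hence, for a family of constant size whose members and union have known boundaries, we can test well-linkedness and carry out (c) and (d) in $O(1)$ time by exhaustive search. To *regroup* a family means to form the unions given by (c).

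Let $\mathrm{size}(x)$ be the number of leaves below a node $x$ of a full binary tree. For an integer $s\ge1$, an internal node is *$s$-critical* if $\lceil\mathrm{size}(\cdot)/s\rceil$ is larger at that node than at both of its children. The components that remain after deleting the $s$-critical nodes are the *$s$-bridges*. The $1$-bridges are the leaves.

**Lemma 2.2** (after [13]). *Suppose the tree has $m$ leaves.*

*(a) An $s$-bridge has at most $s$ leaves. They are the leaves below its top node $a$, except for those below at most one critical node $z$.*

*(b) There is one $s$-bridge if $m\le s$, and there are at most $4m/s$ otherwise.*

*(c) For an integer $S\ge1$, every $s$-bridge lies in an $Ss$-bridge, and every $Ss$-bridge contains at most $6S+1$ of them.*

In a narrow tree, the union of the leaves of a bridge has its boundary inside $\partial a\cup\partial z$, so it has $\lambda\le4p$. Both lemmas are proved in Appendix A.

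## 3 Dynamization Framework

### 3.1 Hierarchies

A *tiling* is a partition of $\mathcal E$ into well-linked sets, called *clusters*, each stored with its boundary. The tiling is *threaded* if it comes with the following doubly linked lists:

- for each vertex $v$, a list $L_v$ of the clusters with $v$ in their boundary, stored only if it is nonempty;
- a list $L_\emptyset$ of all the clusters.

The framework calls one static routine, given by Theorem 4.1. From a threaded tiling with $m$ clusters, it builds a narrow tree on them in $O(m)$ work and $O(\log n)$ span.

Let $N$ be the power of two with $(w+2)n\le N<2(w+2)n$, and put

$$H=\log_2N,\qquad\theta_j=N/2^j,\qquad S=16K,\qquad D=100K^2 .$$

**Definition 3.1** (Hierarchy). A *hierarchy* is a sequence of tilings $P_0,\dots,P_H$ in which $P_0$ consists of the single elements, and each cluster of $P_j$ with $j\ge1$ is the union of at most $D$ clusters of $P_{j-1}$, its *children*. Write $n_j=|P_j|$. The hierarchy is *balanced* if $n_j\le\theta_j$ for all $j$.

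A cluster may have just one child, and equal sets on different levels are different clusters. The bound $n_0\le\theta_0$ always holds.

**Definition 3.2** (Loose cluster). A cluster on level at least 2, with $d$ children and $g$ grandchildren, is *loose* if $d>1+g/16$.

We store parent and child pointers. For each level we keep a pool of its clusters, a pool of its loose clusters and a pool of free records.

**Lemma 3.1** (Tightening). *Let $t$ be a loose cluster on level $j+1$. In $O(1)$ time its children can be replaced by strictly fewer clusters, so that the result is a hierarchy and no tiling other than $P_j$ changes.*

*Proof.* If $g\le D$, make all the grandchildren the children of one new cluster. It equals $t$ as a set, so it is well-linked.

Otherwise, build a narrow tree on the $g\le D^2$ grandchildren and regroup the leaves of each $D$-bridge. This gives at most $4Kg/D\le g/16$ clusters, each with at most $D$ children. ∎

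**Lemma 3.2** (Capping). *Let $h<H$, and let $P_h$ be a threaded tiling with $m\le2\theta_h$ clusters. Levels $h+1,\dots,H$ that satisfy their quotas can be built in $O(m+\log n)$ work and $O(\log n)$ span.*

*Proof.* Build a narrow tree on $P_h$. For $i=1,\dots,H-h$, form level $h+i$ by regrouping, within each $S^i$-bridge, the clusters of level $h+i-1$.

Each bridge receives at most $K$ clusters. By Lemma 2.2(c), it starts from at most $K(6S+1)\le D$ clusters, which bounds the number of children. If $m\le S^i$, the only bridge is $\mathcal E$, and it receives one cluster. Otherwise

$$n_{h+i}\le 4Km/S^i\le 8K\theta_h/S^i\le\theta_{h+i}.$$

For the implementation, note that $S$ is a power of two. The largest $i$ for which a node is $S^i$-critical can therefore be read off from the highest differing bit of $\mathrm{size}-1$ at the node and at its larger child. Sort the nodes by this value.

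In step $i$, assign a processor to the root and to each child of an $S^i$-critical node. A processor at the top of a bridge visits the $O(S)$ critical nodes and bridges of the previous step that the bridge contains. It crosses each such bridge in one move, using that bridge's stored node $z$, and it obtains boundaries from the local rule. The step takes constant span and $O(1+m/S^i)$ work. The pools of all the new levels are filled at the end by prefix sums. ∎

### 3.2 Batch updates

Consider a batch of size $k$. *Mark* every deleted edge, and the first loop of every vertex that is relabeled or is an endpoint of an updated edge. At most $3k$ elements are marked. An old cluster is *dirty* if it contains a marked element, and *clean* otherwise.

Set the *budget* to $B=4Dk$. Let $h$ be the largest level with $\theta_h\ge4DB$, or $0$ if there is none. Then

$$h<H,\qquad\theta_h=O(k),\qquad h+1=O(\log(1+n/k)).\tag{3}$$

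The dirty clusters on levels $0,\dots,h$ form a forest with at most $3k$ leaves. A node of this forest is a *base* if it is a leaf or has at least two dirty children.

The *chain* of a base $b$ is the maximal sequence $b=t_0,t_1,\dots,t_r$ of successive parents in this forest in which no $t_i$ with $i\ge1$ is a base. There are at most $6k$ chains, and they partition the forest.

**Algorithm 1: Batch update**

1. **Mark.** Find the dirty clusters on levels $0,\dots,h$ and their chains.
2. **Sweep.** For each chain in parallel, start with $\mathcal X_0=\mathcal Y_0=\emptyset$. For $i=1,\dots,r$, create two families of clusters on the level of $t_i$:
   - $\mathcal Y_i$, by regrouping the clean children of $t_i$;
   - $\mathcal X_i$, by regrouping $\mathcal X_{i-1}\cup\mathcal Y_{i-1}$.
3. **Lift.** The *orphans* are the clusters of $\mathcal X_r\cup\mathcal Y_r$ for every chain, the clean children of bases, the marked loops and the inserted edges. Carry each orphan up to level $h$ by one-child clusters.
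4. **Cap.** Thread the new level $h$. Discard the deleted edges, the dirty clusters on levels $1,\dots,h$, and all levels above $h$. Rebuild those upper levels by Lemma 3.2.
5. **Repair.** For all odd $j\in[1,h]$ in parallel, tighten any $B$ loose clusters on level $j+1$, or all of them if there are fewer. Update the pools. Then do the same for the even $j\in[1,h]$.

### 3.3 Correctness

**Lemma 3.3.** *A set of unmarked old elements has the same boundary before and after the batch. It is therefore well-linked before the batch if and only if it is well-linked after it.*

*Proof.* Let $v$ be incident with the set. If $v$ is an endpoint of an updated edge, its marked loop lies outside the set, so $v$ is a boundary vertex at both times. Otherwise the elements incident with $v$ do not change. The second claim follows by applying the first to all subsets. ∎

**Lemma 3.4.** *After Step 4 we have a hierarchy for the new graph. It satisfies $n_j\le\theta_j+B$ for $1\le j\le h$, and $n_j\le\theta_j$ on all other levels.*

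*Proof.* Clean clusters remain well-linked by Lemma 3.3.

In a chain, $\mathcal Y_i$ partitions $t_i\setminus t_{i-1}$, and by induction $\mathcal X_i$ partitions $t_{i-1}\setminus b$. Both sets are unmarked. Both are differences of two old clusters, so they have $\lambda\le2p$. Their boundaries can be computed by the local rule in the old graph, and they are the same in the new graph.

Thus $\mathcal X_i$ and $\mathcal Y_i$ each have at most $K$ clusters. A cluster of $\mathcal Y_i$ has at most $D$ children, and a cluster of $\mathcal X_i$ has at most $2K\le D$.

Below level $h$, each surviving or new cluster has exactly one parent. It keeps a clean parent, or receives a parent in the sweep, or is lifted. Hence levels $0,\dots,h$ are tilings of the new element set.

On each of the levels $1,\dots,h$, the new clusters are:

- at most $2K$ for each of the at most $6k$ chains;
- at most $D$ for each of the at most $3k$ bases that are not leaves;
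- at most $3k$ for the marked loops and inserted edges.

Their number is at most $(12K+3D+3)k\le B$. In particular $n_h\le2\theta_h$, also when $h=0$, so Lemma 3.2 applies. ∎

The next lemma is the reason that a fixed budget suffices.

**Lemma 3.5.** *Let $1\le j\le h$. Suppose that $n_i\le\theta_i+B$ for $i=j\pm1$ and that $n_j>\theta_j$. Then level $j+1$ has at least $B$ loose clusters.*

*Proof.* Suppose it has $\ell$ loose clusters. Summing the numbers of children over level $j+1$ gives

$$n_j\le n_{j+1}+\frac{n_{j-1}}{16}+D\ell .$$

Since $\theta_j\ge4DB$, it follows that

$$D\ell>\theta_j-\Big(\frac{\theta_j}{2}+B\Big)-\frac{2\theta_j+B}{16}=\frac{3\theta_j}{8}-\frac{17B}{16}\ge\frac{\theta_j}{4}\ge DB.\qquad∎$$

**Theorem 3.1** (Consistency). *Algorithm 1 turns a balanced hierarchy for the old graph into a balanced hierarchy for the new graph.*

*Proof.* A tightening on level $j+1$ replaces clusters of $P_j$ and leaves the sets of $P_{j-1}$ and $P_{j+1}$ unchanged. Tightenings on the same level act on disjoint sets. Tightenings for different $j$ of the same parity write to different fields. Thus the tightenings of one pass do not interfere.

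No $n_i$ increases, so the upper bounds of Lemma 3.4 hold at the start of both passes. Consider level $j$ at the start of its pass. If it meets its quota, it continues to do so. Otherwise Lemma 3.5 supplies $B$ tightenings. Each removes at least one cluster, and the excess is at most $B$. ∎

### 3.4 Cost analysis

**Theorem 3.2.** *A balanced hierarchy occupies $O(n)$ space and can be built in $O(n)$ work and $O(\log n)$ span. Algorithm 1 takes $O(k\log(1+n/k))$ work and $O(\log n)$ span.*

*Proof.* The quotas sum to less than $2N$. The adjacency lists and loops thread $P_0$, so Lemma 3.2 with $h=0$ builds the hierarchy.

*Steps 1–3.* One processor per marked element walks up $h$ levels. Concurrent writes select one visitor for each dirty cluster, and compacting the table of visits lists the bases. One processor per chain, and one per inserted edge, then performs $O(1)$ operations per level. It writes into preassigned slots and also lifts its own orphans. The pools of all these levels are updated in parallel. The total cost is $O(k(h+1))$ work and $O(\log n)$ span.

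*Threading in Step 4.* We use the old hierarchy to avoid sorting. The level-$h$ clusters made of old elements, together with the deleted edges, partition the old element set. Regard them as the leaves of a tree. Its internal nodes are the bases above level $0$, the chain tops $t_r$ with $r\ge1$, and the old clusters above level $h$. The children of a chain top are its base and the sets in $\mathcal X_r\cup\mathcal Y_r$. Every other internal node keeps its old children. This tree has $O(k)$ nodes, each with at most $D$ children.

For each node $x$ and each vertex $v$ in its old boundary, we compute the part of $L_v$ that comes from below $x$. A leaf cluster contributes itself, and a deleted edge contributes nothing. The marked loop at $v$ also contributes the adjacency list of the edges inserted at $v$.

An internal node concatenates the lists of its children in $O(1)$ time. If $v$ is not in the boundary of that node, then $L_v$ is complete. Processing the levels in order takes $O(k(h+1))$ work and $O(H)$ span. The list $L_\emptyset$ is read from the pool of level $h$. By (3), capping then costs $O(k+\log n)$ work.

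*Step 5.* Each pass performs at most $B$ constant-time tightenings per level. Looseness must be re-evaluated only at new clusters, at tightened clusters and at the parents of tightened clusters. So there are $O(k)$ pool operations per level, and they run in parallel across the levels.

The total work is $O(k(h+1)+\log n)$. This is $O(k\log(1+n/k))$ by (3), since $k\log(1+n/k)\ge\log(1+n)$. ∎

## 4 Contracting Graphs of Bounded Treewidth

We now supply the static routine. In place of rake and compress, it has a single operation, which merges a few nearby clusters whose union is well-linked.

### 4.1 Algorithm

Two clusters of a threaded tiling are *neighbors* if they are consecutive in some $L_v$ or in $L_\emptyset$. Each cluster has at most $2p+2$ neighbors, whatever the degrees in $G$. Distances below refer to this neighbor graph. Let $R=16K^3(p+1)+2K$.

A *group* is a set of at least two clusters, at pairwise distance at most $R$, whose union is well-linked. Two groups *conflict* if they share a cluster or contain neighboring clusters. Each cluster lies in $O(1)$ groups, and the conflict graph has maximum degree $\Delta=O(1)$.

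**Algorithm 2: One round of contraction**

1. Every cluster enumerates the groups that contain it.
2. Select a set of pairwise non-conflicting groups, by one of the rules in Appendix B.2.
3. Replace each selected group by its union, and record a narrow tree on its members.

Steps 1 and 3 take constant time per cluster. A vertex $v$ in the boundary of a member lies in the boundary of the union exactly when $L_v$ has an entry outside the set. This can be seen from the entries adjacent to those of the members. The local rule and Lemma 2.1(b) then decide whether the union is well-linked.

The union takes over one member's entry in $L_\emptyset$ and in the list of each of its boundary vertices. The other entries are spliced out. These splices are independent because selected groups are not adjacent.

When one cluster remains, the recorded trees combine into a narrow tree on the original clusters.

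### 4.2 Analysis

The following two statements are proved in Appendix B.

**Lemma 4.1.** *There is a constant $\delta>0$ such that every threaded tiling with $m\ge2$ clusters has at least $\delta m$ groups.*

**Theorem 4.1.** *Given a threaded tiling with $m\ge2$ clusters, a narrow tree on them of height $O(\log m)$, with all boundaries and sizes, can be computed deterministically in $O(m)$ work and $O(\log m)$ span.*

## 5 Parallel Dynamic Tree Decompositions

### 5.1 Building and maintaining the decomposition

Each cluster with at least two children stores a narrow tree on them. It is computed in $O(1)$ time when the cluster is created or tightened. Together with the one-child clusters, these trees form a rooted tree of height at most $DH$ whose leaves are the elements.

Let the *bag* of a node be the union of its boundary and the boundaries of its children. The bags containing $v$ form the minimal subtree that spans the elements incident with $v$. Every edge lies in the bag of its own leaf. Hence the bags form a tree decomposition.

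At a node with two children, each vertex of the bag lies in at least two of the three boundaries. Every bag therefore has at most $3\cdot2p/2=9w+9$ vertices.

**Summaries.** A *summary scheme* specifies which $O(1)$-word strings are valid summaries of a labeled set of elements with a given boundary of size at most $2p$. Validity depends only on the set, its labels and its boundary. The scheme provides constant-time routines that summarize a single element, and that combine valid summaries of two disjoint sets into a valid summary of their union whenever all three boundaries have size at most $2p$.

The standard proofs of Courcelle's theorem give such schemes [3, 7]. For a CMSO$_2$ sentence, the summary is the logical type of the subgraph with its boundary, which ranges over a finite set. For the minimum or maximum weight of a CMSO$_2$-definable set, the summary lists the best weight for each type of partial solution.

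**Theorem 5.1.** *For any summary scheme, a valid summary of every cluster can be maintained within the bounds of Theorem 3.2.*

*Proof.* A new cluster computes its summary from those of its children, along its narrow tree. A surviving cluster has the same elements, labels and boundary as before, so its summary remains valid. This includes a tightened cluster and all of its ancestors, so a repair never propagates upward. ∎

Theorems 3.1, 3.2 and 5.1 prove Theorem 1.1.

Bodlaender and Hagerup [5] convert any tree decomposition of constant width and linear size into one of minimum width, deterministically, in $O(n)$ work and $O(\log n)$ span. Applying this to our initial decomposition proves Theorem 1.2.

### 5.2 Applications

The summary of the root gives, for example, 3-colorability, Hamiltonicity, and the optimum weight of an independent set, a dominating set or a Steiner tree.

A *query* temporarily labels $O(1)$ vertices and asks for the resulting summary of the root. Connectivity, distance and minimum cut value between two vertices are examples. A query is answered in $O(\log n)$ time by recomputing, in private memory, the summaries above the first loops of those vertices. Any number of queries can therefore run concurrently.

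**Batch queries.** Queries that label one vertex each can share work. An example is the distance from a designated source.

**Theorem 5.2.** *A batch of $k\le n$ one-vertex queries takes $O(k\log(1+n/k))$ work and $O(\log n)$ span.*

The bounds for updates and for queries cannot both be improved, for any batch size.

**Theorem 5.3.** *Let $1\le k<n$. Any data structure for a weighted $n$-vertex path that supports batches of $k$ weight changes, and batches of $k$ queries for the distance from one end, needs $\Omega(k\log(1+n/k))$ work for some batch.*

Both proofs are in Appendix C.

## 6 Conclusion

Graphs of any fixed treewidth admit parallel batch-dynamic algorithms with the same work as forests and with logarithmic span. Balance is enforced by counting clusters on each level, so the damage from an update can be repaired wherever a repair is available.

Three limitations remain. The bound on treewidth is a promise. The constants grow very rapidly with $w$, because groups are found by exhaustive search. Finally, the hierarchy depends on the update history, so we do not show that change propagation itself attains these bounds. Whether some static algorithm for tree decompositions has computation distance $O(k\log(1+n/k))$, in the sense of [1], is left open.

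## A Well-linked Sets and Bridges

**Proof of Lemma 2.1.** (a) Take a tree decomposition of width $w$ and attach each element as a leaf to a bag that contains its vertices. Binarize the tree by copying bags, remove the subtrees without elements, and suppress one-child nodes. The result is a full binary tree on $\mathcal E$ in which every node has $\lambda\le w+1$.

Suppose that $\lambda(A)>p$. Call a node $Z$ *heavy* if $\lambda(A\cap Z)\ge\lambda(A)$. The root is heavy and no leaf is. So some heavy node $Z$ has children $Z_1,Z_2$ that are not heavy. Put $Z_3=\mathcal E\setminus Z$.

We have $\lambda(A\setminus Z_i)\ge\lambda(A)$ for $i=1,2$ because $A$ is well-linked, and for $i=3$ because $Z$ is heavy. By (2), $\lambda(Z_i\setminus A)\le w+1$ for each $i$. These three sets have union $\mathcal E\setminus A$, so $\lambda(A)\le3(w+1)=p$, a contradiction.

(b) Let $(X_1,X_2)$ be a violating partition and let $A\in\mathcal X$. Since $A$ is well-linked, we may assume that $\lambda(A\cap X_1)\ge\lambda(A)$. Then (1) gives $\lambda(X_1\cup A)\le\lambda(X_1)$. Since $A\setminus X_2=A\cap X_1$, inequality (2) gives $\lambda(X_2\setminus A)\le\lambda(X_2)$. So the partition is still violating after all of $A$ is moved into $X_1$. Do this for each member in turn.

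(c) If $X$ is not well-linked, split it by (b) and recurse. The bound follows from $2^{\lambda(X_1)}+2^{\lambda(X_2)}\le2^{\lambda(X)}$.

(d) Assume that $|\mathcal X|\ge2$. If $X$ is not well-linked, split it by (b). Otherwise $\lambda(X)\le p$, and splitting off any one member leaves a set with $\lambda\le2p$. In either case, recurse on both sides. ∎

**Proof of Lemma 2.2.** Put $c(x)=\lceil\mathrm{size}(x)/s\rceil-1$. The children $x_1,x_2$ of $x$ satisfy $c(x_1)+c(x_2)\le c(x)$. A subtree whose root has $c=0$ contains no critical node.

(a) If $c(a)=0$, the bridge is the whole subtree of $a$. Otherwise, each non-critical node with positive $c$ has one child with the same value and one child with value $0$. Following the first kind of child from $a$ leads to a critical node $z$ with $c(z)=c(a)$. Hence $\mathrm{size}(a)-\mathrm{size}(z)<s$.

(b) By induction, the subtree of $x$ has at most $\max(0,2c(x)-1)$ critical nodes. If both children have positive value, this follows from $c(x_1)+c(x_2)\le c(x)$. If one child has value $0$, then $x$ is critical only when the value of the other child is less than $c(x)$.

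The top of each bridge is the root or a child of a critical node. For $m>s$ this gives at most $4c(\text{root})-1<4m/s$ bridges.

(c) A node is $s$-critical exactly when some multiple of $s$ is at least the size of its larger child and less than its own size. So every $Ss$-critical node is $s$-critical.

In an $Ss$-bridge, $c$ drops by at most $S$ along the path from $a$ to $z$. The part of this path inside the bridge therefore has at most $S$ nodes that are $s$-critical. The subtrees hanging off the path, or the whole bridge if there is no $z$, have at most $Ss$ leaves. They contain at most $2S$ more such nodes. Deleting $3S$ nodes leaves at most $6S+1$ components. ∎

## B Analysis of Contraction

### B.1 Proof of Lemma 4.1

Let $s=16K^3$. If $m\le s$, the set of all clusters is a group: their union is $\mathcal E$, and they are within distance $s\le R$ along $L_\emptyset$. Assume that $m>s$.

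By Lemma 2.1(c) and the pigeonhole principle, we have the following.

> $(*)$ Any set of more than $K$ clusters at pairwise distance at most $R$, whose union has $\lambda\le4p$, contains a group.

For the analysis only, take a narrow tree on the clusters and consider its at most $4m/s$ $s$-bridges. Within a bridge $Y$, join two clusters if they are consecutive in $L_v$ for some $v\notin\partial Y$. Call the resulting components *fragments*.

A fragment is connected in the neighbor graph and has at most $s$ clusters. Its boundary lies in $\partial Y$, because for $v\notin\partial Y$ a list $L_v$ that meets the fragment lies entirely inside it.

Suppose that at least half of the clusters lie in fragments with more than $K$ clusters. There are then at least $m/(2s)$ such fragments, and each contains a group by $(*)$.

Otherwise there are at least $m/(2K)$ *small* fragments, with at most $K$ clusters each. Sort them into *classes* according to their boundaries. Each boundary is a subset of the boundary of a bridge, so there are at most $4Km/s$ classes.

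*Assigning classes to lists.* Let $Q$ be the graph formed by placing a clique on the boundary of each bridge. We claim that $Q$ has treewidth less than $4p$.

Label each edge of the narrow tree by the boundary of its lower endpoint, and contract every bridge to a node. Let the bag of a node be the union of the labels of its incident edges. For each vertex, the edges whose labels contain it form a subtree. A bridge has at most two incident edges, so its bag has at most $4p$ vertices, and this bag contains its boundary. The bag of a critical node has at most $3p$ vertices, as in Section 5.1. This proves the claim.

Hence the vertices of $Q$ can be ordered so that each has fewer than $4p$ later neighbors. Assign the class with boundary $U\ne\emptyset$ to the list $L_v$, where $v$ is the first vertex of $U$. Since $U$ is a clique of $Q$, each list receives at most $2^{4p}=K$ classes. Assign the class with empty boundary to $L_\emptyset$.

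*Finding short runs.* Every small fragment has an entry in the list assigned to its class. Choose one such entry. Order the fragments of each class by these entries, and cut the sequence into *runs* of $K+1$ fragments, discarding at most $K$ fragments per class. The number of runs is at least

$$\frac1{K+1}\Big(\frac m{2K}-\frac{4K^2m}{s}\Big)\ge\frac m{8K^2}.$$

The runs of one class span disjoint intervals of its list. All the lists together have at most $(p+1)m$ entries, so the intervals of all the runs have total length at most $K(p+1)m$. At least half of the runs therefore span intervals of length at most $16K^3(p+1)$.

The clusters of such a run are at pairwise distance at most $R$. The boundary of their union lies in the common boundary of its fragments. By $(*)$, each such run contains a group. The runs are disjoint, so there are at least $m/(16K^2)$ groups.

In all cases we may take $\delta=1/(2s)$. ∎

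### B.2 Proof of Theorem 4.1

We may assume that $m$ exceeds a suitable constant. Groups have $O(\log m)$-bit identifiers. Three steps of color reduction give a proper coloring of the conflict graph with $q=(\log\log\log m)^{O(1)}$ colors. Put $\tau=\lceil\log m/\log\log m\rceil$, so that $q^2\tau=o(\log m)$.

We use two selection rules.

- **Greedy.** For each color in turn, select every group of that color that conflicts with no selected group. This selects at least a $1/(\Delta+1)$ fraction of the groups.
- **Seeded.** Given a *seed* $\Sigma\subseteq\{1,\dots,q\}$, select a group if its color is in $\Sigma$ and no conflicting group has its color in $\Sigma$. A uniformly random seed selects each group with probability at least $2^{-\Delta-1}$. So some seed selects at least that fraction.

Let $\varepsilon=\delta2^{-\Delta-1}$. Call a round *good* if it multiplies the quantity (number of clusters) $-\,1$ by at most $1-\varepsilon$. By Lemma 4.1, every greedy round is good, and in every state some seed gives a good round. A seeded round takes constant span, and its outcome is determined by the state and the seed.

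*Phase 1.* Run $O(\log\log m)$ greedy rounds, until at most $1+m/\log^2m$ clusters remain. In each round, sort the groups by color before selecting, and compact the cluster array afterward. A round takes $O(\tau)$ span and work linear in the current size, plus $O(q)$. The sizes decrease geometrically, so the phase takes $O(m)$ work and $O(\log m)$ span.

*Phase 2.* Run $O(q\tau)$ greedy rounds with no sorting or compaction, until at most

$$m_2=1+\frac{m}{2^{q\tau}\log^2m}$$

clusters remain. Then compact once. Each round takes $O(q)$ span, so the phase takes $O(q^2\tau)=O(\log m)$ span. It runs on an array of length $O(m/\log^2m)$, so its work is $O(m)$.

*Phase 3.* Proceed in epochs. In each epoch, make one copy of the current threaded tiling for each of the $2^{q\tau}$ sequences of $\tau$ seeds. Run the corresponding $\tau$ seeded rounds on all the copies in parallel, and count the remaining clusters of each copy by prefix sums.

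Some sequence makes every round good. So in some copy, (number of clusters) $-\,1$ has been multiplied by at most $(1-\varepsilon)^\tau$. Choose such a copy by a concurrent write and commit its merges.

An epoch takes $O(\tau)$ span, and $O(\log m/\tau)$ epochs leave a single cluster. The phase takes $O(\log m)$ span and $O(2^{q\tau}m_2\log m)$ work. This is $O(m)$ because $2^{q\tau}=m^{o(1)}$.

A merge of $r$ clusters creates $r-1$ tree nodes. They are stored in slots reserved for the $r-1$ clusters that disappear, and their sizes and boundaries are computed during the merge. There are $O(\log m)$ rounds in total, and each adds $O(1)$ to the height of the tree. ∎

## C Batch Queries and the Lower Bound

**Proof of Theorem 5.2.** For a node $x$ of the decomposition, call a summary of $\mathcal E\setminus x$ its *context*. The complement has the same boundary as $x$. The context of a node is obtained in $O(1)$ time from the context of its parent and the summary of its sibling, if it has one. The root has the empty context.

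Choose $h$ as in Section 3.2. Compute, from the top down, the contexts of all $O(k)$ clusters on levels $h$ and above. Each query then walks up from the first loop of its vertex to level $h$, and computes contexts on the way back down. Finally it combines the context of the loop with the summary of the relabeled loop. The work is $O(k(h+1))$ and the span is $O(\log n)$. ∎

**Proof of Theorem 5.3.** We apply the information transfer argument of Pătraşcu and Demaine [20] to $k$ segments at once.

If $k>(n-1)/2$, reading a batch already takes the claimed work. Otherwise let $M\ge2$ be the largest power of two with $kM\le n-1$, and choose $k$ edge-disjoint segments of $M$ edges each. All weights start at zero. Let $\sigma$ be the bit-reversal permutation of $\{0,\dots,M-1\}$.

In step $i=0,\dots,M-1$, one batch gives edge $\sigma(i)$ of every segment an independent uniform weight in $\{0,\dots,n-1\}$. Two query batches then ask for the distances to the start of each segment and to the far end of its updated edge.

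Consider two sibling dyadic intervals of steps $I$ and $J$, each of length $L$, with $I$ first. The positions in $\sigma(I)$ and $\sigma(J)$ alternate, beginning with $\sigma(I)$. Given the weights chosen outside $I$, the answers during $J$ therefore determine all $kL$ weights chosen during $I$.

Those answers can be reproduced from the weights chosen outside $I$, together with the addresses and contents of the cells that are read during $J$ and were last written during $I$. Each such cell is described by $O(\log n)$ bits, so their expected number is $\Omega(kL)$.

Each read is counted for at most one pair $(I,J)$. Summing over all pairs gives $\Omega(kM\log M)$ reads in $3M$ batches. ∎
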